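# Polynomial-Time Learning of Decision Trees with Smoothed Markov Random Field Predictors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning a decision tree from random examples is a long-standing problem in learning theory. It can be solved in polynomial time when the predictors are independent and their means are randomly perturbed. For dependent predictors, such a result has been available only for functions of logarithmically many variables. We show that trees of polynomial size and arbitrary depth can be learned in polynomial time under every Markov random field of bounded width and order whose external field is randomly perturbed. The field is unknown, its graph is arbitrary, and no mixing or high-temperature condition is needed. The method rests on a Stein identity for local contrasts of the predictor, which locates the relevant sets of variables before the regression function is estimated. For weakly interacting fields we also learn DNF formulas, and learn decision trees agnostically, in polynomial time. As an application, we answer a question of Awasthi, Feldman and Kanade on local membership queries.

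## 1 Introduction

Finding the combinations of binary features that determine an outcome is a basic task in statistics and machine learning. In genetics, for instance, one observes many dependent markers $X\in\{-1,1\}^p$ together with a trait $Y$, and the trait may respond only to certain joint patterns of markers. A common description of such a relationship is the rule model

$$
\mathbb E(Y\mid X)=g(X)=\sum_{l=1}^s\beta_lT_l(X),\qquad |\beta_l|\le1. \tag{1}
$$

Here $T_l$ is a *conjunction*, that is, the indicator that the coordinates in a set $U_l\subset[p]=\{1,\dots,p\}$ take prescribed values. We call $U_1,\dots,U_s$ the *sets of impact*. They are unknown and may have any size. Every decision tree with $s$ leaves and values in $[-1,1]$ has the form (1).

The difficulty is computational. The classical algorithm for Boolean trees takes time $p^{O(\log s)}$ (Ehrenfeucht and Haussler, 1989). Without assumptions on the distribution, polynomial time is impossible under a subexponential learning-with-errors assumption (Vardi, 2026).

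Kalai and Teng (2008) showed that trees become learnable in polynomial time if the coordinates of $X$ are independent and their means are randomly perturbed. Kalai, Samorodnitsky and Teng (2009) extended this to DNF formulas and to agnostic learning of trees. Both papers ask whether independence can be dropped.

The strongest answer we know of is due to Chandrasekaran and Klivans (2025), who introduced Markov random fields with a randomly perturbed external field. They learn functions of $O(\log p)$ variables in polynomial time when the dependency graph has degree $O(\log p)$. Their algorithm finds the relevant variables and then tabulates the function. This does not extend to a tree of polynomial size, in which all $p$ variables may be relevant.

We settle the problem for decision trees in this model. Every function of the form (1) can be learned from $\mathrm{poly}(s)\log p$ observations in time $\mathrm{poly}(s,p)$, at any fixed temperature and with no bound on the degree (Theorem 3.1). For weakly interacting fields, which include product distributions, we also obtain the two further results of Kalai, Samorodnitsky and Teng (Corollary 3.1). DNF formulas at low temperature, and completely arbitrary base distributions, remain open.

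Our method transfers an idea of Poß et al. (2020) from functional regression. They correlate the response with a local contrast of a Gaussian predictor, namely its value at a point minus the average of two neighboring values. By Stein's lemma, this correlation is governed by an average derivative of $g$ at a point of impact and is negligible elsewhere. The points can therefore be found first and $g$ estimated afterwards. We construct such contrasts of every order for a Markov random field. Poß et al. assume that the average derivatives are nonzero, whereas we derive this from the perturbation.

Several other works are related. Chandrasekaran and Klivans (2025) use a first-order statistic of a similar kind, a covariance conditional on the neighbors of a variable. Stein operators for Ising models appear in Bresler and Nagaraj (2019). Growing candidate sets one variable at a time goes back to Kalai and Teng (2008) and is also used by Awasthi, Feldman and Kanade (2013). Chandrasekaran et al. (2026) and Feng et al. (2026) learn constant-depth circuits under classes of graphical models by low-degree regression, which takes quasi-polynomial time. Heidari and Khardon (2025) learn DNF formulas under certain Bayesian networks, but use membership queries.

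Section 2 treats the estimation of sets of impact, and Section 3 the subsequent estimation of $g$. Section 4 contains the application to local membership queries. All proofs are in the appendices.

## 2 Estimating sets of impact

We describe the framework (Section 2.1), the algorithm (Section 2.2) and its guarantees (Section 2.3). Section 2.4 weakens the assumptions on the field.

### 2.1 Theoretical framework

Write $x^V=\prod_{j\in V}x_j$. Every function on $\{-1,1\}^p$ is a multilinear polynomial $\varphi=\sum_V\varphi_Vx^V$. Its mixed derivatives are

$$
\partial_S\varphi(x)=\sum_{V\supset S}\varphi_Vx^{V\setminus S}=2^{-|S|}\sum_{y\in\{-1,1\}^S}y^S\varphi(y,x_{-S}).
$$

For $a\ge1$ we use the submultiplicative norm $\|\varphi\|_{(a)}=\sum_V|\varphi_V|a^{|V|}$. The class of functions of the form (1) is denoted by $\mathcal G_s$. It is closed under every $\partial_S$.

**Assumption 2.1.** *The predictor $X$ has distribution*

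$$
\mu(x)\propto\exp\Big(\psi(x)+\sum_{j=1}^ph_jx_j\Big),\qquad p\ge2,
$$

*where:*

*a) $\psi$ is an unknown polynomial of degree at most $t$ (the order, $t\ge1$), with $\|\partial_j\psi\|_{(1)}\le\lambda$ for all $j$ (the width);*

*b) $h_1,\dots,h_p\in[-1,1]$ are unknown independent random variables with densities bounded by $1/(2\sigma)$, where $0<\sigma\le1/2$.*

The polynomial $\psi$ and the conditional law of $Y\in[-1,1]$ given $X$ are fixed first, and we put $g(x)=\mathbb E(Y\mid X=x)$. Then $h$ is drawn once, and we observe i.i.d. pairs $(X_i,Y_i)$.

The symbols $\mathbb E$, $\mathbb P$ and the $L^2(\mu)$ norm $\|\cdot\|$ refer to a given $h$, while $\mathbf E$ and $\mathbf P$ average over $h$. The parameters $\lambda,\sigma,t$ are known constants, and $C,C_1,\dots$ depend only on them. Running times count arithmetic operations.

For $t=1$, Assumption 2.1 describes smoothed product distributions. For $t=2$, it covers Ising models and spin glasses with bounded couplings on bounded-degree graphs, as well as dense models such as the Curie–Weiss model. In each case any fixed temperature is allowed. Condition b) includes the perturbation used by Chandrasekaran and Klivans (2025).

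At low temperature, all variables may be strongly correlated with $Y$, so raw correlations say little about the sets of impact. We use instead the *local contrasts*

$$
Z_S(x)=\frac{x^S}{2^{|S|}\,\mu(x_S\mid x_{-S})},\qquad S\subset[p].
$$

Let $H_j=\partial_j\psi+h_j$ and $m_j=\tanh H_j=\mathbb E(X_j\mid X_{-j})$. For a single site,

$$
Z_{\{j\}}=\frac{x_j-m_j}{1-m_j^2}. \tag{2}
$$

This is the rescaled difference between a coordinate and its prediction from its neighbors. It is the counterpart of the second difference in Poß et al. (2020).

**Theorem 2.1.** *For every function $\varphi$ and every $S\subset[p]$,*

$$
\mathbb E\big(Z_S(X)\varphi(X)\big)=\mathbb E\big(\partial_S\varphi(X)\big)=:\vartheta_S(\varphi).
$$

*In particular, $\mathbb E(Z_S(X)Y)=\vartheta_S:=\vartheta_S(g)$. Under (1), $\vartheta_S=0$ unless $S$ is contained in a set of impact.*

Two obstacles remain. First, an average derivative can vanish by cancellation. For a parity under the uniform distribution, $\vartheta_A=0$ for all proper subsets $A$ of its support. The perturbation $h$ removes such cancellations.

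Second, we must show that the sets we can detect suffice to approximate $g$. Truncating a tree at some depth does not show this, because the truncation error can greatly exceed the smallest signal that remains. The following proposition resolves the difficulty. Call a distribution *$b$-unbiased* if $\mu(x_j\mid x_{-j})\ge b>0$ for all $j$ and $x$. Under Assumption 2.1 this holds with

$$
\Lambda=\lambda+2,\qquad b=1/(1+e^{2\Lambda}).
$$

**Proposition 2.1.** *For each $b\in(0,1/2]$ there is a constant $C_0$ such that the following holds for every $b$-unbiased distribution, every $q\in\mathcal G_s$ and every $\epsilon\in(0,1/2]$.*

*a) There are $K\le C_0\log(s/\epsilon)$ and $\gamma\ge(\epsilon/s)^{C_0}$, depending only on $b,s,\epsilon$, such that*

$$
\Big\|q-\sum_{|S|\le K,\ |q_S|\ge\gamma}q_Sx^S\Big\|\le\epsilon.
$$

*b) $\|q\|\ge(|q_\emptyset|/s)^{C_0}$.*

*c) At most $(s/\epsilon)^{C_0}$ sets $S$ satisfy $\|\partial_Sq\|\ge\epsilon$.*

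By a), one sparse polynomial approximates $g$ under all $b$-unbiased distributions at once. By b), applied to $q=\partial_Sg$, each of its monomials leaves a visible derivative under the actual distribution. This holds even when that distribution is nearly singular to the uniform one.

### 2.2 Estimation algorithm

Let $x^{\oplus F}$ be $x$ with the coordinates in $F$ flipped, and let $F_{<j}=\{i\in F:i<j\}$. Since $\mu(x^{\oplus\{j\}})/\mu(x)=\exp(-2x_jH_j(x))$, we have

$$
Z_S(x)=\frac{x^S}{2^{|S|}}\sum_{F\subset S}\frac{\mu(x^{\oplus F})}{\mu(x)}
=\frac{x^S}{2^{|S|}}\sum_{F\subset S}\exp\Big(-2\sum_{j\in F}x_jH_j(x^{\oplus F_{<j}})\Big). \tag{3}
$$

Computing a contrast thus requires neither a partition function nor simulation from $\mu$.

**Algorithm 2.1 (Estimating sets of impact).** The inputs are a maximal order $K$ and a threshold $\tau$.

1. **Estimate** each $H_j$ from the first half of the sample, using the algorithm of Klivans and Meka (2017). Truncate the estimate $\widehat H_j$ to $[-\Lambda,\Lambda]$.
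2. **Define** $\widehat Z_S$ by inserting $\widehat H_j$ into (3). Let $\widehat\vartheta_S$ be the mean of $\widehat Z_S(X_i)Y_i$ over the second half of the sample, computed only when needed.
3. **Start** with $\widehat{\mathcal S}_0=\{\emptyset\}$.
4. **Repeat** for $k=1,\dots,K$:
$$
\widehat{\mathcal S}_k=\big\{A\cup\{j\}:\ A\in\widehat{\mathcal S}_{k-1},\ j\notin A,\ |\widehat\vartheta_{A\cup\{j\}}|\ge\tau\big\}.
$$
5. **Return** $\widehat{\mathcal S}=\bigcup_{k=0}^K\widehat{\mathcal S}_k$.

The representation (1) is not unique. The algorithm therefore aims at those subsets of the $U_l$ that are needed to reconstruct $g$.

### 2.3 Finite sample results

**Theorem 2.2.** *Under Assumption 2.1 there are constants $C_1,C_2$ with the following property. Let $K,s\ge1$ and $\gamma,\delta\in(0,1/2]$, and run Algorithm 2.1 with*

$$
\tau=(2^{-K}\gamma\delta/s)^{C_1},\qquad n=2\lceil\tau^{-C_2}\log p\rceil .
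$$

*With probability at least $1-\delta$ over $h$ and the sample:*

*a) $|\widehat{\mathcal S}|\le\tau^{-3}$, and the running time is $O(\tau^{-4}np^t)$;*

*b) $\widehat{\mathcal S}$ contains every $S$ with $|S|\le K$ and $|\vartheta_S|\ge\gamma$;*

*c) if $g\in\mathcal G_s$, then $\widehat{\mathcal S}$ contains every $S$ with $|S|\le K$ and $|g_S|\ge\gamma$.*

Parts a) and b) hold for an arbitrary regression function $g$. The cost depends on $K$ through $2^{O(K)}$, whereas exhaustive search costs about $p^K$. Interactions of logarithmic order are therefore accessible in polynomial time.

### 2.4 Generalizations

For $g\in\mathcal G_s$, the polynomial form of $\psi$ is needed only in Step 1. Let $\psi$ be any function with $|\partial_j\psi|\le\lambda$ pointwise. Suppose we can obtain efficiently computable $\widehat H_j$ with any prescribed inverse-polynomial error $\|\widehat H_j-H_j\|$.

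The proof of Theorem 2.2 c) then applies unchanged. Since $|\vartheta_S|\le\|\partial_Sg\|$, Proposition 2.1 c) bounds the size of $\widehat{\mathcal S}$. Rule models are therefore still learnable in polynomial time.

This covers, for example, bounded-width fields of unbounded order on a known graph of degree $O(\log p)$. For these, Step 1 is run on the polynomially many monomials in the neighbors of $j$.

## 3 Subsequent estimation of $g$

Once $\widehat{\mathcal S}$ is available, it remains to estimate $g$. Section 3.1 treats the rule model at any temperature. Section 3.2 treats arbitrary regression functions under weak interactions.

### 3.1 Decision trees and rule models

Choose $K$ and $\gamma$ as in Proposition 2.1 a), and run Algorithm 2.1. On a fresh sample, fit

$$
\widehat g(x)=\sum_{S\in\widehat{\mathcal S}}\widehat c_Sx^S \tag{4}
$$

by least squares, subject to $|\widehat c_S|\le1$.

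**Theorem 3.1.** *Let Assumption 2.1 hold, let $g\in\mathcal G_s$, and let $\epsilon,\delta\in(0,1/2]$. With probability at least $1-\delta$ over $h$ and the sample, the estimator (4) satisfies*

$$
\mathbb E\big(\widehat g(X)-g(X)\big)^2\le\epsilon
$$

*and is computed from $(s/(\epsilon\delta))^C\log p$ observations in time $(s/(\epsilon\delta))^Cp^t\log p$.*

*In particular, if $g$ is a $\pm1$-valued decision tree with $s$ leaves and any depth, then $\mathbb P(\operatorname{sign}\widehat g(X)\ne g(X))\le\epsilon$.*

For Ising models, the running time is nearly quadratic in $p$. As in the product case, the exponent $C$ depends on the size of the perturbation. We have not tried to optimize it.

### 3.2 DNF formulas and agnostic learning

We now drop (1) and restrict the interactions instead.

**Assumption 3.1.** *For every $j$, $\ \sum_{V\ni j,\ |V|\ge2}2^{|V|}|\psi_V|\le1/4$.*

For an Ising model with couplings $J_{jk}$, this reads $\sum_k|J_{jk}|\le1/16$. It places no further restriction on the external field or on the degree.

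**Theorem 3.2.** *Let Assumptions 2.1 and 3.1 hold, let $g$ be arbitrary, and let $\alpha,\delta\in(0,1/2]$. With probability at least $1-\delta$, one can compute in time $(p/(\alpha\delta))^C$ a function $f:\{-1,1\}^p\to[-1,1]$, evaluable within the same time, such that*

$$
\big|\mathbb E\big((Y-f(X))\varphi(X)\big)\big|\le\alpha
$$

*for every conjunction $\varphi$ and for $\varphi=\operatorname{sign}f$.*

Here and below, $\operatorname{sign}0=1$.

**Corollary 3.1.** *Let Assumptions 2.1 and 3.1 hold, and let $Y\in\{-1,1\}$. With probability at least $1-\delta$, one can compute in time $(ps/(\epsilon\delta))^C$ a classifier whose error probability is:*

*a) at most $\epsilon$, if $Y$ is given by a DNF formula with $s$ terms;*

*b) in all cases, at most $\epsilon$ more than that of the best decision tree with $s$ leaves.*

## 4 Decision trees from local membership queries

In the model of Awasthi, Feldman and Kanade (2013), the learner may query $g$ at points within a small Hamming distance of its random examples. They call a distribution *locally $\alpha$-smooth* if the probabilities of neighboring points differ by a factor of at most $\alpha$. Such a distribution is $1/(1+\alpha)$-unbiased.

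They learn trees of logarithmic depth under these distributions, and trees of polynomial size under product distributions. Their first open question asks whether trees without a depth restriction can be learned under locally smooth distributions. Local queries give direct access to $\partial_Sg$, so Proposition 2.1 answers this question without any perturbation.

**Corollary 4.1.** *Fix $\alpha\ge1$. Under every locally $\alpha$-smooth distribution, decision trees with $s$ leaves can be learned to error $\epsilon$ with probability $1-\delta$ in time $\mathrm{poly}(p,s,1/\epsilon,\log(1/\delta))$. All queries lie within distance $O(\log(s/\epsilon))$ of the examples.*

## Appendix A. Identifying sets of impact

### A.1 The local contrasts

**Proof of Theorem 2.1.** Conditionally on $X_{-S}$, the denominator of $Z_S$ cancels the law of $X_S$. Hence

$$
\mathbb E(Z_S\varphi\mid X_{-S})=2^{-|S|}\sum_yy^S\varphi(y,X_{-S})=\partial_S\varphi(X).
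$$

Taking expectations gives the identity. The last assertion holds because $\partial_ST_l=0$ unless $S\subset U_l$. ∎

For $a\ge1$, put $D_a=a\exp(2\Lambda a^t)$.

**Lemma A.1.** *Let Assumption 2.1 a) hold. There are numbers $z_{S,V}\ge0$, not depending on $h$, such that for all $h\in[-2,2]^p$ and all $a\ge1$,*

$$
|(Z_S)_V|\le z_{S,V},\qquad\sum_Vz_{S,V}\,a^{|V|}\le D_a^{|S|}. \tag{5}
$$

*Moreover, for all such $h$ and every function $\varphi$,*

$$
\sum_{|S|\le K}\vartheta_S(\varphi)^2\le D_2^K\|\varphi\|^2. \tag{6}
$$

**Proof.** Let $\Psi=\psi+\sum_jh_jx_j$ and $\overline\Psi_V=|\psi_V|+2\cdot\mathbf 1\{|V|=1\}$. For $F\subset S$,

$$
\frac{\mu(x^{\oplus F})}{\mu(x)}=\exp\Big(-2\sum_{|V\cap F|\text{ odd}}\Psi_Vx^V\Big).
$$

Expand the exponential and use (3). The absolute values of the coefficients of $Z_S$ are then at most the coefficients $z_{S,V}$ of

$$
x^S\exp\Big(2\sum_{V\cap S\ne\emptyset}\overline\Psi_Vx^V\Big).
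$$

Since $\sum_{V\cap S\ne\emptyset}\overline\Psi_V\le\Lambda|S|$, submultiplicativity gives (5).

By Theorem 2.1,

$$
\sum_{S'}|\mathbb E(Z_SZ_{S'})|=\sum_{S'}|\mathbb E\,\partial_{S'}Z_S|\le\sum_Vz_{S,V}2^{|V|}\le D_2^{|S|}.
$$

The symmetric Gram matrix of $(Z_S)_{|S|\le K}$ therefore has operator norm at most $D_2^K$. This gives (6) by duality. ∎

### A.2 The perturbation prevents cancellation

For a function $q$ and a set $V$, let

$$
M_V(q)=\sum_{y\in\{-1,1\}^V}\big|\mathbb E\big(q(X)\mathbf 1\{X_V=y\}\big)\big|.
$$

Then $|\mathbb E(q\varphi)|\le M_V(q)$ whenever $|\varphi|\le1$ and $\varphi$ depends only on $x_V$.

The next lemma is a variant of the anticoncentration arguments of Kalai and Teng (2008) and Chandrasekaran and Klivans (2025). In this form, $q$ may depend on all coordinates.

**Lemma A.2.** *Let $\psi$ be arbitrary, let Assumption 2.1 b) hold, and let $q$ not depend on $h$. Put $\kappa=8/\sqrt\sigma$. For all $V$ and all $u>0$,*

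$$
\mathbf P\big(|\mathbb Eq|<uM_V(q)\ \big|\ h_{-V}\big)\le\kappa^{|V|}\sqrt u. \tag{7}
$$

*Moreover, $M_V(q)$ changes by a factor of at most $e^{4|V|}$ as $h_V$ varies over $[-1,1]^V$.*

**Proof.** Fix $h_{-V}$, and let $c_y$ be the value of $\mathbb E(q\mathbf 1\{X_V=y\})$ at $h_V=0$. Then

$$
\mathbb E(q\mathbf 1\{X_V=y\})=\frac{c_ye^{\langle y,h_V\rangle}}{N(h_V)},\qquad e^{-|V|}\le N(h_V)\le e^{|V|},
$$

where $N$ does not depend on $y$. This proves the last assertion.

For real $c$ we claim that

$$
\mathbf E\,|1+ce^{\pm2h_j}|^{-1/2}\le2/\sqrt\sigma .
$$

This is clear for $c\ge0$. For $c<0$, let $h_0\in\mathbb R$ be the zero of $h\mapsto1+ce^{\pm2h}$. Then $|1+ce^{\pm2h_j}|\ge\min(|h_j-h_0|,1/2)$. By the density bound, the expectation is at most $(2\sigma)^{-1}\int_{-\sigma}^\sigma|v|^{-1/2}dv=2/\sqrt\sigma$.

Consequently, for $a\ne0$ and any real $a'$,

$$
\mathbf E\,|ae^{\pm h_j}+a'e^{\mp h_j}|^{-1/2}\le2\sqrt{e/\sigma}\;|a|^{-1/2}.
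$$

Let $F=\sum_yc_ye^{\langle y,h_V\rangle}$ and $c^*=\max_y|c_y|$. If $c^*=0$, then (7) is trivial. Otherwise fix a maximizing $y$ and integrate out the $h_j$, $j\in V$, one at a time. At each step take $a$ to be the coefficient of $e^{y_jh_j}$. Induction on $|V|$ gives

$$
\mathbf E\big(|F|^{-1/2}\mid h_{-V}\big)\le(2\sqrt{e/\sigma})^{|V|}(c^*)^{-1/2}.
$$

The event in (7) implies $|F|<u(2e)^{|V|}c^*$. Markov's inequality and $2\sqrt2\,e<8$ now give (7). ∎

### A.3 Proof of Proposition 2.1

Under a $b$-unbiased distribution, the chain rule gives $b^{|A|}\le\mu(x_A\mid x_{-A})\le(1-b)^{|A|}$. Hence, for every function $\varphi$ and every conjunction $T$ on a set $U$,

$$
\|\partial_A\varphi\|\le b^{-|A|/2}\|\varphi\|,\qquad
\|\partial_AT\|\le\mathbf 1\{A\subset U\}\,2^{-|A|}(1-b)^{(|U|-|A|)/2}. \tag{8}
$$

Write $q=\sum_l\beta_lT_l$ and $w_l=|U_l|$. Let $R>1$ solve $R^2+2(1-2b)R=3$.

We evaluate the polynomials at $\rho x$ for complex $\rho$. A conjunction prescribing the values $y_j$, $j\in U$, satisfies

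$$
|T(\rho x)|^2=\prod_{j\in U}\frac{1+|\rho|^2+2y_jx_j\operatorname{Re}\rho}{4}.
$$

We have $|\mathbb E(X_j\mid X_{-j})|\le1-2b$. For $|\rho|\le R$, each of these nonnegative factors therefore has conditional expectation at most $1$ given the other coordinates. Removing the factors successively gives $\|T(\rho\,\cdot)\|\le1$, so

$$
\|q(\rho\,\cdot)\|\le s\qquad\text{for }|\rho|\le R. \tag{9}
$$

*Part a).* The degree-$k$ part of $q$ is the coefficient of $\rho^k$ in $q(\rho\,\cdot)$. By (9) and Cauchy's formula, its norm is at most $sR^{-k}$. Let $K$ be the smallest positive integer with $sR^{-K}/(R-1)\le\epsilon/2$. Discarding all degrees above $K$ then costs at most $\epsilon/2$.

The coefficients of $T_l$ are $\pm2^{-w_l}$ on the subsets of $U_l$ and zero elsewhere. Since $4/3<\sqrt2$,

$$
\sum_{|S|\le K}|q_S|^{1/2}\le\sum_l2^{-w_l/2}\sum_{k\le K}\binom{w_l}k\le3^K\sum_l2^{-w_l/2}(4/3)^{w_l}\le s3^K.
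$$

Discarding, in addition, the coefficients with $|q_S|<\gamma$ costs at most $\sqrt\gamma\,s3^K$. We take $\gamma=(\epsilon/(2s3^K))^2$.

*Part b).* We use analytic continuation in a noise parameter, a device familiar from population recovery (Polyanskiy, Suresh and Wu, 2017). The polynomial $\Phi(\rho)=\mathbb E\,q(\rho X)$ satisfies $\Phi(0)=q_\emptyset$, and $|\Phi|\le s$ on $|\rho|\le R$.

By multilinearity,

$$
q((1+z)x)=\sum_Az^{|A|}x^A\partial_Aq(x).
$$

The geometric mean of the two bounds obtained from (8) gives

$$
\|\partial_Aq\|\le b^{-|A|/4}\|q\|^{1/2}\sum_{l:\,A\subset U_l}(1-b)^{(w_l-|A|)/4}.
$$

Put $r_0=b^{1/4}(1-(1-b)^{1/4})$. For $|z|\le r_0$, summation over $A$ yields

$$
|\Phi(1+z)|\le\|q\|^{1/2}\sum_l\big(|z|b^{-1/4}+(1-b)^{1/4}\big)^{w_l}\le s\|q\|^{1/2}.
$$

The map $\chi(v)=(Rv+1)/(1+v/R)$ sends the closed unit disc onto $\{|\rho|\le R\}$, with $\chi(0)=1$ and $\chi(-1/R)=0$. Choose $0<r_1<1/R$, depending only on $b$, such that $|\chi(v)-1|\le r_0$ for $|v|\le r_1$. Define $\omega\in(0,1)$ by $r_1^\omega=1/R$.

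Hadamard's three-circles theorem, applied to $\Phi\circ\chi$ with radii $r_1<1/R<1$, gives

$$
|q_\emptyset|\le\big(s\|q\|^{1/2}\big)^\omega s^{1-\omega}=s\|q\|^{\omega/2}.
$$

Since $|q_\emptyset|\le s$, part b) holds for every $C_0\ge2/\omega$.

*Part c).* By (8) and $1/2\le\sqrt{1-b}$,

$$
\|\partial_Sq\|\le\sum_{l:\,S\subset U_l}(1-b)^{w_l/2}.
$$

If $\|\partial_Sq\|\ge\epsilon$, then $S$ lies in some $U_l$ with $(1-b)^{w_l/2}\ge\epsilon/s$. There are at most $s$ such sets $U_l$. Each has size $O(\log(s/\epsilon))$, and hence polynomially many subsets. ∎

## Appendix B. Estimating sets of impact

We use Theorem 3.1 of Klivans and Meka (2017), which states the following. Let $(W,B)\in[-1,1]^N\times\{0,1\}$ satisfy $\mathbb E(B\mid W)=\ell(w\cdot W)$. Here $\ell:\mathbb R\to[0,1]$ is a known nondecreasing $1$-Lipschitz function, and $\|w\|_1\le L$ for a known $L$. From $n=O(L^2\eta^{-2}\log(N/(\eta\delta)))$ observations, one can find in time $O(Nn)$ a vector $v$ such that, with probability at least $1-\delta$,

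$$
\mathbb E\big(\ell(v\cdot W)-\ell(w\cdot W)\big)^2\le\eta.
$$

**Lemma B.1.** *Let Assumption 2.1 hold and fix $h$. With $C\xi^{-4}\log(p/(\xi\delta))$ observations and $O(p^t)$ time per observation, Step 1 achieves $\max_j\|\widehat H_j-H_j\|\le\xi$ with probability at least $1-\delta$. In that case, for all $|S|\le K$,*

$$
|\widehat Z_S|\le e^{2\Lambda K},\qquad\mathbb E|\widehat Z_S-Z_S|\le2Ke^{4\Lambda K}\xi. \tag{10}
$$

**Proof.** We have $\mathbb P(X_j=1\mid X_{-j})=\ell(2H_j)$, where $\ell$ is the logistic function. Apply the cited theorem to the monomials of degree less than $t$ in $X_{-j}$, with $L=2\Lambda$ and failure probability $\delta/p$. Truncation does not increase the error, and $\ell'$ is bounded away from zero on $[-2\Lambda,2\Lambda]$. Taking $\eta$ proportional to $\xi^2$ proves the first assertion.

All exponents in (3), true or estimated, lie in $[-2\Lambda K,2\Lambda K]$. For $|F|\le K$, the law of $X^{\oplus F}$ has density at most $e^{2\Lambda K}$ with respect to $\mu$. The mean value theorem now gives (10). ∎

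**Proof of Theorem 2.2.** Apply Lemma B.1 with $\xi=\tau e^{-4\Lambda K}/(8K)$. Then apply Hoeffding's inequality and a union bound over at most $(p+1)^K$ sets. For $C_1\ge1$ and sufficiently large $C_2$, and for every $h$, we obtain

$$
\max_{|S|\le K}|\widehat\vartheta_S-\vartheta_S|\le\tau/2 \tag{11}
$$

with probability at least $1-\delta/3$.

Under (11), a set $S$ with $|S|\le K$ belongs to $\widehat{\mathcal S}$ whenever $|\vartheta_A|\ge2\tau$ for all $A\subset S$. We show that, for each of b) and c), this condition holds for all the required sets except with $\mathbf P$-probability at most $\delta/3$.

*Part a).* Under (11), each nonempty selected set has $|\vartheta_S|\ge\tau/2$. By (6),

$$
|\widehat{\mathcal S}|\le1+4D_2^K\tau^{-2}\le\tau^{-3}
$$

for large $C_1$. At most $p|\widehat{\mathcal S}|$ statistics are computed, each at cost $O(nK2^Kp^{t-1})$.

*Part b).* Fix $A\subset S$ with $|S|\le K$, and consider the event

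$$
\mathcal B_{A,S}=\{|\vartheta_S|\ge\gamma,\ |\vartheta_A|<2\tau\}.
$$

There are too many pairs $(A,S)$ to bound all these probabilities by a common value and sum. We bound each of them by a multiple of $\mathbf E\vartheta_S^2$ instead.

Put $q=\partial_Ag$ and $z_V=z_{S\setminus A,V}$. Theorem 2.1 gives

$$
|\vartheta_S|=|\mathbb E(Z_{S\setminus A}\,q)|\le\sum_Vz_V|\mathbb E(qX^V)|.
$$

Let $u=4\tau D_1^K/\gamma$ and $\mathcal E_V=\{|\mathbb Eq|<uM_V(q)\}$. On $\mathcal B_{A,S}\setminus\mathcal E_V$ we have $|\mathbb E(qX^V)|\le2\tau/u=\gamma/(2D_1^K)$. In all cases $|\mathbb E(qX^V)|\le1$. By (5), it follows that $\sum_Vz_V\mathbf 1_{\mathcal E_V}\ge\gamma/2$ on $\mathcal B_{A,S}$.

Let $\mathcal F_V$ be the event that $|\vartheta_S|\ge\gamma$ for at least one value of $h_V\in[-1,1]^V$. This event depends only on $h_{-V}$ and contains $\mathcal B_{A,S}$. By (7),

$$
\mathbf P(\mathcal B_{A,S})\le\frac2\gamma\sum_Vz_V\,\mathbf P(\mathcal E_V\cap\mathcal F_V)\le\frac{2\sqrt u}\gamma\sum_Vz_V\,\kappa^{|V|}\,\mathbf P(\mathcal F_V). \tag{12}
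$$

On $\mathcal F_V$, the last assertion of Lemma A.2 gives $M_V(\partial_Sg)\ge\gamma e^{-4|V|}$ for every $h_V$. Apply (7) to $\partial_Sg$, with $\kappa^{-2|V|}/4$ in place of $u$. It shows that

$$
|\vartheta_S|\ge\tfrac14\gamma(e^4\kappa^2)^{-|V|}
$$

with conditional probability at least $1/2$. Therefore

$$
\mathbf P(\mathcal F_V)\le32\gamma^{-2}(e^8\kappa^4)^{|V|}\,\mathbf E\vartheta_S^2.
$$

Insert this into (12) and use (5) with $a=e^8\kappa^5$. Summing over $A$ and $S$ with the help of (6), we obtain

$$
\sum_{A,S}\mathbf P(\mathcal B_{A,S})\le64\gamma^{-3}\sqrt u\,(2D_aD_2)^K\le(2^K/\gamma)^C\sqrt\tau.
$$

This is at most $\delta/3$ for large $C_1$.

*Part c).* Let $\mathcal D$ consist of all subsets of sets $S$ with $|S|\le K$ and $|g_S|\ge\gamma$. This family does not depend on $h$. Parseval's identity under the uniform distribution gives $|\mathcal D|\le2^K\gamma^{-2}$.

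We have $(\partial_Sg)_\emptyset=g_S$ and $\partial_Sg=\partial_{S\setminus A}\partial_Ag$ for $A\subset S$. Proposition 2.1 b) and (8) thus imply that, for every $h$,

$$
\|\partial_Ag\|\ge\zeta:=b^{K/2}(\gamma/s)^{C_0}\qquad\text{for all }A\in\mathcal D. \tag{13}
$$

Fix $A\in\mathcal D$ and write $q=\partial_Ag=\sum_{l\le s}\beta_l'T_l'$ with $|\beta_l'|\le1$. Then

$$
\zeta^2\le\|q\|^2\le\sum_l|\mathbb E(qT_l')|.
$$

For every $h$, some $l$ therefore satisfies $|\mathbb E(qT_l')|\ge\zeta^2/s$. Since $|q|\le1$, the conjunction $T'_l$ has probability at least $\zeta^2/s$. It thus involves at most

$$
W=\frac{\log(s/\zeta^2)}{\log(1/(1-b))}
$$

variables.

If $|\vartheta_A|<2\tau$, then the event in (7) occurs with $u=2\tau s/\zeta^2$ and with $V$ the set of variables of this conjunction. For each $A$ there are at most $s$ possible sets $V$, and they do not depend on $h$. Hence

$$
\mathbf P\Big(\min_{A\in\mathcal D}|\vartheta_A|<2\tau\Big)\le2^K\gamma^{-2}s\,\kappa^W\sqrt{2\tau s/\zeta^2}\le(2^Ks/\gamma)^C\sqrt\tau.
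$$

This too is at most $\delta/3$ for large $C_1$. ∎

## Appendix C. Subsequent estimation of $g$

### C.1 Decision trees and rule models

**Proof of Theorem 3.1.** Apply Theorem 2.2 with failure probability $\delta/2$, and with $K,\gamma$ from Proposition 2.1 a). Then $1/\tau$ and $m=|\widehat{\mathcal S}|$ are at most $(s/(\epsilon\delta))^C$.

By Theorem 2.2 c) and $|g_S|\le1$, the polynomial in Proposition 2.1 a) is feasible in (4). Its squared distance from $g$ is at most $\epsilon^2\le\epsilon/2$.

Up to an additive constant, the risk $\mathbb E(Y-\sum_Sc_SX^S)^2$ is a quadratic function of $c$ determined by the moments $\mathbb E(X^SX^{S'})$ and $\mathbb E(YX^S)$. By Hoeffding's inequality, $O(m^4\epsilon^{-2}\log(m/\delta))$ fresh observations estimate all these moments within $\epsilon/(24m^2)$, with probability at least $1-\delta/2$. The quadratic function is then estimated within $\epsilon/8$, uniformly on $[-1,1]^m$.

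Solve the convex empirical problem to accuracy $\epsilon/4$, which takes polynomial time. This gives

$$
\|\widehat g-g\|^2\le\epsilon/2+2\cdot\epsilon/8+\epsilon/4=\epsilon.
$$

For $\pm1$-valued $g$, a wrong sign implies $(\widehat g-g)^2\ge1$. ∎

**Proof of Corollary 4.1.** Let $b=1/(1+\alpha)$, and choose $K,\gamma$ as in Proposition 2.1 a). For $|S|\le K$, the value $\partial_Sg(X_i)$ is obtained from at most $2^K$ queries within distance $K$ of $X_i$.

Inequality (13) used only unbiasedness, so it holds here. Run Steps 3–5 of Algorithm 2.1 with the statistic $n^{-1}\sum_i(\partial_Sg(X_i))^2$ and the threshold $\zeta^2/2$. With $n=O(\zeta^{-4}K\log(p/\delta))$, all these statistics are within $\zeta^2/4$ of their means, with probability at least $1-\delta/2$.

The output then contains $\mathcal D$. Each nonempty selected set has $\|\partial_Sg\|\ge\zeta/2$, so the output has polynomial size by Proposition 2.1 c). The least squares step of the preceding proof completes the argument. ∎

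### C.2 DNF formulas and agnostic learning

Under weak interactions, the average derivatives of a function control all its correlations. The proof is a contraction argument in the style of the Kirkwood–Salsburg equations.

**Lemma C.1.** *Under Assumptions 2.1 and 3.1, all functions $r$ and $\varphi$ satisfy*

$$
|\mathbb E(r\varphi)|\le\|\varphi\|_{(2)}\max_{S\subset[p]}(4/5)^{|S|}|\vartheta_S(r)|.
$$

**Proof.** Write $H_j=c+P$, where $c$ is the constant term. Assumption 3.1 says that $\|P\|_{(2)}\le1/8$. Since $|\tanh z|\le1$ for $|\operatorname{Im}z|\le\pi/4$, the $k$th Taylor coefficient of $\tanh$ at $c$ is at most $(4/\pi)^k$ in absolute value. Thus

$$
\|m_j-\tanh c\|_{(2)}\le\sum_{k\ge1}(2\pi)^{-k}<\tfrac15.
$$

With $v=|\tanh c|$, it follows that

$$
\|m_j\|_{(2)}+\tfrac54\|1-m_j^2\|_{(2)}\le v+\tfrac15+\tfrac54\big(1-v^2+\tfrac25v+\tfrac1{25}\big)\le1.95. \tag{14}
$$

Define

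$$
M=\max_{S,U\subset[p]}(4/5)^{|S|}2^{-|U|}\big|\mathbb E(X^U\partial_Sr)\big|.
$$

By linearity, for all $\varphi$ and $S$,

$$
|\mathbb E(\varphi\,\partial_Sr)|\le M(5/4)^{|S|}\|\varphi\|_{(2)}. \tag{15}
$$

Suppose that $M>0$ and that the maximum is attained at a pair $(S,U)$ with $U\neq\emptyset$. Pick $j\in U$. Neither $m_j$ nor $x^{U\setminus\{j\}}$ depends on $x_j$. Hence (2) and Theorem 2.1 give

$$
\mathbb E(X^U\partial_Sr)=\mathbb E\big(X^{U\setminus\{j\}}m_j\,\partial_Sr\big)+\mathbb E\big(X^{U\setminus\{j\}}(1-m_j^2)\,\partial_j\partial_Sr\big).
$$

Here $\partial_j\partial_Sr$ equals $\partial_{S\cup\{j\}}r$ if $j\notin S$, and is zero otherwise. Now (14) and (15) yield $M\le1.95M/2$, a contradiction.

The maximum is therefore attained with $U=\emptyset$. Inequality (15) with $S=\emptyset$ proves the lemma. ∎

We also need the large average derivatives of our own hypothesis $f$. Theorem 2.2 does not apply, because $f$ depends on $h$. However, $f$ can be evaluated anywhere, which permits a search similar to that of Kushilevitz and Mansour (1993).

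**Lemma C.2.** *Let Assumptions 2.1 and 3.1 hold and fix $h$. Suppose that $\max_j\|\widehat H_j-H_j\|\le\xi=(2^{-K}\gamma/p)^{C_3}$, for a sufficiently large constant $C_3$.*

*Given $f:\{-1,1\}^p\to[-1,1]$, one can compute with probability at least $1-\delta'$ a list $\mathcal L(f)$ that contains every $S$ with $|S|\le K$ and $|\vartheta_S(f)|\ge\gamma$. The time, the number of fresh observations and the number of evaluations of $f$ are polynomial in $2^K$, $p$, $1/\gamma$ and $\log(1/\delta')$.*

**Proof.** Obtain $\widetilde X$ by flipping each coordinate of $X$ independently with probability $1/4$. Define

$$
Q(A)=\mathbb E\Big(\mathbb E\big(\partial_Af(X)\mid\widetilde X\big)^2\Big).
$$

Given $\widetilde X$, the law of $X$ is the same field with $h$ replaced by $h+\frac12(\log3)\widetilde X\in[-2,2]^p$. Applying (6) conditionally gives

$$
\sum_{|A|\le K}Q(A)\le D_2^K. \tag{16}
$$

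Moreover, $\mathbb E(\widetilde X^V\mid X)=2^{-|V|}X^V$. For $A\subset S$ and $|S|\le K$, Theorem 2.1 and (5) therefore give

$$
|\vartheta_S(f)|\le\sum_Vz_{S\setminus A,V}\,2^{|V|}\big|\mathbb E\big(\partial_Af(X)\widetilde X^V\big)\big|\le D_2^K\sqrt{Q(A)}.
$$

Every subset of a required set thus has $Q(A)\ge\nu:=\gamma^2D_2^{-2K}$.

It suffices to estimate the $Q(A)$ within $\nu/4$. Steps 3–5 of Algorithm 2.1 with threshold $\nu/2$ then find all required sets. By (16), they select at most $1+4D_2^K/\nu$ sets.

We have $Q(A)=\mathbb E(\partial_Af(X)\,\partial_Af(X'))$, where $X'$ is a conditionally independent copy of $X$ given $\widetilde X$. To approximate $X'$, run the random-scan Gibbs sampler for this conditional law, starting at the observed $X$.

First use the true $H_j$. Flipping coordinate $i$ changes the update probability at $j\ne i$ by at most $\sum_{V\supset\{i,j\}}|\psi_V|$. The sum of these bounds over $j$ is at most

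$$
\sum_{V\ni i}(|V|-1)|\psi_V|\le1/16.
$$

Couple two chains by updating the same site, with the two updates optimally coupled. Their expected Hamming distance contracts by a factor of at most $1-1/(2p)$ per step. After $L=\lceil2p\log(32p/\nu)\rceil$ steps, the chain is within total variation distance $\nu/32$ of its stationary law, from every starting point.

Now replace $H_j$ by $\widehat H_j$. The exact chain started at $X$ is stationary given $\widetilde X$, so each of its states has unconditional law $\mu$. The exact and estimated chains can therefore be coupled to agree for all $L$ steps, except with probability at most $L\xi\le\nu/32$.

The product $\partial_Af(X)\partial_Af(X')$ is bounded by $1$, so the total bias is at most $\nu/8$. Averaging over $O(\nu^{-2}K\log(p/\delta'))$ independent repetitions makes all sampling errors at most $\nu/8$, with probability at least $1-\delta'$. ∎

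**Proof of Theorem 3.2.** We use a truncated correction scheme as in Feldman (2012). Let $W$ be the smallest positive integer with $2(1-b)^W\le\alpha$, and put $\gamma=\alpha(2/3)^W/3$. Let $K$ be the smallest positive integer with $2(4/5)^K\le3\gamma$, and put $B=e^{2\Lambda K}$. The quantities $2^K$, $B$ and $1/\gamma$ are polynomial in $1/\alpha$.

Obtain $\widehat{\mathcal S}$ from Theorem 2.2 with $s=1$. Using Lemma B.1, estimate the $H_j$ again, so accurately that Lemma C.2 applies and $\mathbb E|\widehat Z_S-Z_S|\le\gamma/4$ for all $|S|\le K$.

Start with $f=0$, and repeat the following steps with fresh observations.

1. Compute $\mathcal L(f)$.
2. For $\varphi=\operatorname{sign}f$ and for each $\varphi=\widehat Z_S$ with $S\in\widehat{\mathcal S}\cup\mathcal L(f)$, estimate $\mathbb E((Y-f)\varphi)$ within $\gamma/2$.
3. If all estimates are below $2\gamma$ in absolute value, stop. Otherwise take an offending $\varphi$, and change its sign if necessary so that its estimate is positive. Replace $f$ by the truncation of $f+\gamma B^{-2}\varphi$ to $[-1,1]$.

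In an update, $\mathbb E((g-f)\varphi)\ge\gamma$ and $|\varphi|\le B$. Truncation does not increase the distance from $g$. Hence $\|g-f\|^2$ decreases by at least $\gamma^2/B^2$, and there are at most $B^2/\gamma^2$ updates.

The function $f$ is evaluated by replaying these updates. Dividing the failure probability among the two initial stages and the rounds, the whole procedure succeeds with probability at least $1-\delta$ in time $(p/(\alpha\delta))^C$.

At termination, put $r=g-f$. The stopping rule gives $|\mathbb E(r\operatorname{sign}f)|\le3\gamma\le\alpha$. For the average derivatives there are three cases:

- If $S\in\widehat{\mathcal S}\cup\mathcal L(f)$, the stopping rule and the accuracy of $\widehat Z_S$ give $|\vartheta_S(r)|\le3\gamma$.
- If $|S|\le K$ and $S$ is in neither list, then $|\vartheta_S(r)|\le|\vartheta_S(g)|+|\vartheta_S(f)|\le2\gamma$.
- If $|S|>K$, then $(4/5)^{|S|}|\vartheta_S(r)|\le2(4/5)^K\le3\gamma$.

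A conjunction $T$ on $w$ variables has $\|T\|_{(2)}=(3/2)^w$. If $w\le W$, Lemma C.1 gives $|\mathbb E(rT)|\le3\gamma(3/2)^W=\alpha$. If $w>W$, then $|\mathbb E(rT)|\le2(1-b)^w\le\alpha$. ∎

**Proof of Corollary 3.1.** Apply Theorem 3.2 with $\alpha=\epsilon/(2s+1)$, and use the classifier $\operatorname{sign}f$. The argument for a) follows Kalai, Samorodnitsky and Teng (2009) and Feldman (2012). The argument for b) is of the type used by Gopalan et al. (2023).

*Part a).* Let $T_1,\dots,T_s$ be the terms of the formula, and let $P=2\sum_lT_l-1$. Then $YP\ge1$. Also, $Y-f$ is zero or has the sign of $Y$. The constant $1$ is the empty conjunction, so

$$
\mathbb P(\operatorname{sign}f\ne Y)\le\mathbb E|Y-f|\le\mathbb E\big((Y-f)P\big)\le(2s+1)\alpha=\epsilon.
$$

*Part b).* A $\pm1$-valued tree $c$ with $s$ leaves is a signed sum of $s$ conjunctions. Therefore

$$
\mathbb E(Y\operatorname{sign}f)\ge\mathbb E|f|-\alpha\ge\mathbb E(fc)-\alpha\ge\mathbb E(Yc)-(s+1)\alpha.
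$$

The error probability of a $\pm1$-valued classifier $c'$ is $(1-\mathbb E(Yc'))/2$, and the assertion follows. ∎
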